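# Fractional clique decompositions of almost complete graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Gruslys and Letzter proved that every graph on $n\ge7$ vertices with at most $n-4$ missing edges has a fractional triangle decomposition. We determine the exact bound for every clique $K_r$. It is $n-\binom r2-1$ whenever $n\ge4000r^2$, and this range of $n$ is optimal up to the constant. We also find all extremal graphs, give an exact criterion for decomposability well beyond the bound, and solve the problem for large uniform hypergraphs. The main tool is a spectral condition for fractional decomposability. The same method improves Montgomery's minimum degree bound for $K_r$-decompositions from $1-\frac1{100r}$ to $1-\frac1{(2+o(1))r}$.

## 1. Introduction

Let $|V|=n$ and $r\ge3$. A weighting $\phi:\binom V2\to[0,1]$ is *$r$-decomposable* if the $r$-subsets of $V$ can be given nonnegative weights so that the sets containing each pair $e$ have total weight $\phi(e)$. When $\phi$ is the indicator function of a graph, this is a *fractional $K_r$-decomposition*. Let $f(n,r)$ be the largest $m$ such that every $n$-vertex graph with at most $m$ missing edges has a fractional $K_r$-decomposition.

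### Previous results

Gruslys and Letzter [11] proved, with computer assistance, that $f(n,3)=n-4$ for $n\ge7$, and noted that this fails for $n=6$. De Vas Gunasekara and Horsley [5] proved related results on integral decompositions of $K_r$-divisible graphs, for fixed $r$ and sufficiently large $n$. I know of no earlier determination of $f(n,r)$ for $r\ge4$ and large $n$.

The minimum degree problem has been studied more. Delcourt and Postle [4] proved that minimum degree $3n/4$ forces a fractional triangle decomposition, and Zhang and Ge [17] obtained $31n/33$ for $K_4$. For general $r$, the best known sufficient minimum degree is Montgomery's $(1-\frac1{100r})n$ [15]; see [13] for a recent account. Delcourt, Henderson, Lesgourgues and Postle [2] showed that, for large $r$, the constant $100$ cannot be replaced by any constant below $(1+\sqrt2)/2$.

### New results

**Theorem 1.** Let $r\ge3$.

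(a) If $n\ge4000r^2$, then
$$f(n,r)=n-\binom r2-1.$$
Moreover, every weighting with $\sum_e(1-\phi(e))\le n-\binom r2-1$ is $r$-decomposable.

(b) In the same range, exactly two graphs with $n-\binom r2$ missing edges have no fractional $K_r$-decomposition, up to isomorphism. Their missing edges form a star $K_{1,n-j(r-1)}$ and a vertex-disjoint clique $K_j$, where $j\in\{r-1,r\}$.

(c) The formula in (a) fails for $n=r^2-r$. For all $n\ge2r+2$ we have $f(n,r)=\Theta(\min\{n,n^2/r^2\})$, with absolute implied constants.

For $r=3$ the formula in (a) is that of [11], whose range of $n$ is better. Part (b) and the next theorem go beyond [11] for triangles too.

A *fractional $K_t$-factor* is a nonnegative weighting of the $t$-cliques in which every vertex has total weight $1$. A fractional $K_r$-decomposition induces a fractional $K_{r-1}$-factor in every neighbourhood. This necessary condition turns out to be sufficient far beyond the bound of Theorem 1.

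**Theorem 2.** Let $G$ have $n$ vertices and $m$ missing edges.

(a) Suppose that $n\ge\frac23m+20r\sqrt m+14r^2$, and let $v$ have minimum degree. Then $G$ has a fractional $K_r$-decomposition if and only if $G[N(v)]$ has a fractional $K_{r-1}$-factor.

(b) Suppose that $m\le2n-200\sqrt n$. Then $G$ has a fractional triangle decomposition if and only if every neighbourhood has a fractional perfect matching. For large $n$, this equivalence can fail when $m=2n+5$.

Both theorems rest on a spectral condition. Let $M_\phi$ be the symmetric matrix with zero diagonal and off-diagonal entries $1-\phi(uw)$, and let $\lambda(\phi)$ be its spectral radius. Put
$$T_\phi(uw)=\sum_{z\ne u,w}\phi(uz)\phi(wz).$$
For a graph, $\lambda$ is the spectral radius of the complement, and $T(e)$ is the number of triangles containing the edge $e$.

**Theorem 3.** If $T_\phi(e)\ge14r(\lambda(\phi)+1)$ whenever $\phi(e)>0$, then $\phi$ is $r$-decomposable.

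**Theorem 4.** Every $n$-vertex graph with minimum degree at least $(1-\frac1{14r+2})n$ has a fractional $K_r$-decomposition. For every $\varepsilon>0$ and $r\ge r_0(\varepsilon)$, minimum degree $(1-\frac1{(2+\varepsilon)r})n$ suffices.

The asymptotic minimum degree thresholds for fractional and integral $K_r$-decompositions coincide [9]. So Theorem 4 gives the same improvement for integral decompositions of large $K_r$-divisible graphs.

Fractional decompositions of $k$-uniform hypergraphs into complete hypergraphs $K_r^{(k)}$ are defined as above, with $k$-sets in place of pairs.

**Theorem 5.** Let $r>k\ge2$ and let $n$ be sufficiently large in terms of $r$. Every $k$-uniform hypergraph on $n$ vertices with at most
$$n-k+1-\binom{r-k+2}2$$
missing edges has a fractional $K_r^{(k)}$-decomposition. This bound is best possible.

### Method and credits

Following Montgomery [15], we choose a random clique and make corrections inside larger cliques. We use his observation that $K_{2r+2}$ minus a matching is $r$-decomposable. As in [4], we work with the dual linear program.

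The new ingredient is a random clique that contains each edge with *exactly* the same probability, under a spectral hypothesis only. It is a version of Matérn's thinning [14], with the vertex order and all probabilities chosen recursively. Realising prescribed pair correlations is a classical problem for point processes; see [12].

Covering the edges at a low-degree vertex first is an idea used in [5, 11, 16]. Examples built from a star and a clique appear in [5, 11].

## 2. A random set with prescribed pair probabilities

Throughout this section, fix a weighting $\phi$, a positive vector $\nu$ and a number $\lambda\ge0$ with $M_\phi\nu\le\lambda\nu$ entrywise. One can always take $\lambda=\lambda(\phi)$, by using a Perron vector on each irreducible block. Also fix
$$0<\theta<\frac12,\qquad 0<x\le\frac{\theta}{\lambda+1},\qquad \alpha=\frac{1-\theta}{1-2\theta},\qquad \rho=\frac{\theta^2}{1-\theta}.$$

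**Lemma 6.** There are a linear order on $V$, numbers $q_v\in(0,\theta]$, and numbers $b_{vu}\in[0,1]$ with $b_{vu}=0$ unless $v<u$, such that the following holds. Put
$$\tau_v=\frac{q_v}{1-q_v},\qquad a_u=\prod_v(1+\tau_vb_{vu}),$$
$$\Pi_{uw}=\prod_v(1+\tau_vb_{vu}b_{vw}),\qquad C_{uw}=\sum_v\tau_vb_{vu}b_{vw}.$$
Then:

1. $q_u=xa_u$ and $a_u\le\alpha$ for all $u$.
2. $(1-b_{uw})\Pi_{uw}=\phi(uw)$ for $u<w$.
3. $x\sum_ub_{vu}\nu_u\le\theta\nu_v$ for all $v$.
4. The positive semidefinite matrix $C$ has operator norm at most $\rho/x$.

*Proof.* We choose the vertices one at a time. Let $R$ be the set of vertices not yet chosen. During the construction, $a_u$ and $\Pi_{uw}$ denote the products over the vertices already chosen. For distinct $u,w\in R$, put
$$h_{uw}=1-\frac{\phi(uw)}{\Pi_{uw}}\in[0,1],\qquad p_u=\frac{\nu_u}{a_u},\qquad L_u=x\Big(\nu_u+\sum_{w\in R\setminus\{u\}}h_{uw}\nu_w\Big).$$
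We maintain the invariant $L_u\le\theta p_u$ for all $u\in R$. It holds initially because $x(1+\lambda)\le\theta$.

As the next vertex, choose $v\in R$ with $p_v$ maximal. Set $q_v=xa_v$ and $b_{vu}=h_{vu}$ for $u\in R\setminus\{v\}$. This ensures property 2 and the equation in property 1. Since $x\nu_v=q_vp_v$, the invariant at $v$ says that
$$x\sum_wb_{vw}\nu_w\le(\theta-q_v)p_v.\tag{1}$$
Hence $q_v\le\theta$, and property 3 holds because $p_v\le\nu_v$.

Let primes denote values after this step. We have $h'_{uw}\le h_{uw}+\tau_vb_{vu}b_{vw}$. Using (1) and $x\nu_v=\tau_v(1-q_v)p_v$, we get, for $u\in R\setminus\{v\}$,
$$L_u-L'_u\ge xb_{vu}\nu_v-\tau_vb_{vu}(\theta-q_v)p_v=(1-\theta)\tau_vb_{vu}p_v.\tag{2}$$
By the choice of $v$,
$$p_u-p'_u\le\tau_vb_{vu}p_u\le\tau_vb_{vu}p_v.\tag{3}$$
Since $1-\theta\ge\theta$, the invariant is preserved.

Now let $p_v$ denote its value when $v$ is chosen. The quantity $L_u$ starts at most $\theta\nu_u$ and stays nonnegative. Summing (2) and (3) over the steps before $u$ is chosen therefore gives
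$$\nu_u-\frac{\nu_u}{a_u}\le\sum_v\tau_vb_{vu}p_v\le\frac{\theta}{1-\theta}\nu_u.$$
Thus $a_u\le\alpha$. By (1), we also have $x(C\nu)_u\le\theta\sum_v\tau_vb_{vu}p_v\le\rho\nu_u$. Since $C$ is symmetric and entrywise nonnegative, and $\nu$ is positive, property 4 follows. ∎

**Lemma 7.** There is a random set $I\subseteq V$ with $\mathbb P(e\subseteq I)=x^2\phi(e)$ for every pair $e$, and with the following further properties. Fix $e$ with $\phi(e)>0$ and condition on $e\subseteq I$. Put $X=|I|-2$, $\mu=\mathbb EX$ and $Y=xT_\phi(e)$. Then:

(a) $\mu\ge Y-(\alpha-1)x-\sqrt{(\alpha-1)\rho Y}$.

(b) $\operatorname{Var}X\le(1+\alpha\rho)\mu$.

(c) If $\nu$ is constant, then $\mathbb P(X\le\mu-s)\le\exp\big(-s^2/(2\alpha^3xn+4\alpha s)\big)$ for all $s>0$.

*Proof.* Take the parameters from Lemma 6 and make the following choices independently. Each vertex $v$ is *active* with probability $q_v$. Each arrow $v\to u$ is present with probability
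$$\kappa_{vu}=\frac{(1+\tau_v)b_{vu}}{1+\tau_vb_{vu}},\qquad\text{so that}\qquad 1-\kappa_{vu}=\frac{1-b_{vu}}{1+\tau_vb_{vu}}.$$
Let $I$ be the set of active vertices that receive no arrow from an active vertex.

For $S\subseteq V$, independence gives
$$\mathbb P(S\subseteq I)=\prod_{u\in S}q_u\prod_{v,u\in S}(1-\kappa_{vu})\prod_{v\notin S}\Big(1-q_v+q_v\prod_{u\in S}(1-\kappa_{vu})\Big).$$
Substituting $q_u=x\prod_v(1+\tau_vb_{vu})$ in the first product, we obtain
$$\mathbb P(S\subseteq I)=x^{|S|}\prod_{v,u\in S}(1-b_{vu})\prod_{v\notin S}F_v(S),\tag{4}$$
where
$$F_v(S)=(1-q_v)\prod_{u\in S}(1+\tau_vb_{vu})+q_v\prod_{u\in S}(1-b_{vu}).$$
Write $\tau=\tau_v$ and $b_u=b_{vu}$. Expanding gives
$$F_v(uw)=1+\tau b_ub_w,$$
$$F_v(uwz)=1+\tau(b_ub_w+b_ub_z+b_wb_z)-\tau(1-\tau)b_ub_wb_z.$$
The first identity, (4) and property 2 give $\mathbb P(e\subseteq I)=x^2\phi(e)$. We also have
$$F_v(uw)F_v(uz)\le F_v(uwz)\le F_v(uw)F_v(uz)F_v(wz).\tag{5}$$
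In the first inequality the difference is $\tau b_wb_z(1-b_u)(1+\tau b_u)\ge0$. The second holds because $\tau\le1$.

From now on, condition on $e=\{u,w\}\subseteq I$, where $u<w$. For $z\notin e$, let $\pi_z$ be the conditional probability that $z\in I$, and put $g_z=x\phi(uz)\phi(wz)$. Set $\pi_z=g_z=0$ for $z\in e$. Thus $\sum_z\pi_z=\mu$ and $\sum_zg_z=Y$.

**(a)** Since $u<w$, we have $F_w(uz)=1$. Hence (4), (5) and property 2 give
$$x\ge g_z\ge\pi_z\ge\frac{g_z}{F_z(uw)\Pi_{wz}}\ge g_z(1-\tau_zb_{zw}-C_{wz}).\tag{6}$$
Note that $C_{ww}\le\sum_z\tau_zb_{zw}\le a_w-1\le\alpha-1$, and that $\|g\|_2^2\le xY$. By Cauchy–Schwarz and property 4,
$$\sum_zC_{wz}g_z\le\sqrt{C_{ww}\cdot g^{\mathsf T}Cg}\le\sqrt{(\alpha-1)\rho Y}.$$
Summing (6) over $z$ proves (a).

**(b)** The event $e\subseteq I$ is an intersection of one event for each vertex $v$, which depends only on the activity of $v$ and the arrows from $v$ into $e$. So after conditioning, all activities and all arrows into $V\setminus e$ are still mutually independent. These arrows keep their probabilities. Each $v$ is now active with some probability $q'_v$, where $q'_v=1$ for $v\in e$ and $q'_v\le q_v$ otherwise.

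For $z<z'$ outside $e$, we therefore have $\pi_z=q'_z\prod_v(1-q'_v\kappa_{vz})$ and
$$\mathbb P(z,z'\in I)=q'_zq'_{z'}(1-\kappa_{zz'})\prod_{v\ne z,z'}\Big[(1-q'_v\kappa_{vz})(1-q'_v\kappa_{vz'})+q'_v(1-q'_v)\kappa_{vz}\kappa_{vz'}\Big].$$
For $v\in e$, the last summand vanishes. For $v\notin e$, the expression
$$\frac{q(1-q)\kappa_{vz}\kappa_{vz'}}{(1-q\kappa_{vz})(1-q\kappa_{vz'})}$$
is nondecreasing in $q\in[0,\frac12]$ and equals $\tau_vb_{vz}b_{vz'}$ at $q=q_v$. Also $1-\kappa_{zz'}\le1-q'_z\kappa_{zz'}$. Hence
$$\mathbb P(z,z'\in I)\le\pi_z\pi_{z'}\Pi_{zz'}.$$
Every partial product of $\Pi_{zz'}$ is at most $a_z\le\alpha$, so telescoping gives $\Pi_{zz'}-1\le\alpha C_{zz'}$. By (6), $\|\pi\|_2^2\le x\mu$. Therefore
$$\operatorname{Var}X\le\mu+\alpha\,\pi^{\mathsf T}C\pi\le(1+\alpha\rho)\mu.$$

**(c)** Go through the vertices $v\notin e$ in increasing order, revealing the activity of $v$ and the arrows into $v$. Consider the Doob martingale of $X$.

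Given the past, the martingale takes a fixed value if $v$ is inactive. Relative to this value, making $v$ active adds at most $1$ for $v$ itself. It lowers the conditional probability of each later vertex $z$ by at most $q_z\kappa_{vz}$. By properties 1 and 3,
$$\sum_zq_z\kappa_{vz}\le2\alpha x\sum_zb_{vz}\le2\alpha\theta\le\alpha.$$
So the martingale stays within $\alpha$ of the fixed value. Its increment therefore has absolute value at most $2\alpha$ and conditional variance at most $\alpha^2q_v\le\alpha^3x$.

Freedman's inequality [8] says that, for a martingale with increments bounded by $B$ and total conditional variance at most $\sigma^2$, a deviation of at least $s$ in a given direction has probability at most $\exp(-s^2/(2\sigma^2+2Bs))$. This gives (c). ∎

## 3. Proofs of Theorems 3 and 4

For $y:\binom V2\to\mathbb R$ and $U\subseteq V$, write $y(U)=\sum_{e\subseteq U}y_e$. Let $y^+$ and $y^-$ be the positive and negative parts, so that $y=y^+-y^-$. Call $y$ *valid* if $y(U)\ge0$ for every $r$-set $U$. By Farkas' lemma, $\phi$ is $r$-decomposable if and only if $\sum_ey_e\phi(e)\ge0$ for every valid $y$.

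Define
$$\beta(N)=\begin{cases}-1&\text{if }N<r,\\ 0&\text{if }r\le N\le r+1,\\ \frac1{r(r+1)}&\text{if }r+2\le N\le2r+1,\\ \frac1{2r}&\text{if }N\ge2r+2.\end{cases}$$

**Lemma 8.** If $y$ is valid, then $y(U)\ge\beta(|U|)\,y^-(U)$ for all $U\subseteq V$.

*Proof.* The cases $|U|\le r$ are immediate. If $y(U)\ge c\,y^-(U)$ holds for all sets of some size $N\ge2$, then by averaging it holds for all larger sets. So it suffices to treat the sizes $r+2$ and $2r+2$.

Let $|U|=r+2$. For distinct $a,b\in U$,
$$y_{ab}=y(U)+y(U-a-b)-y(U-a)-y(U-b).$$
All four sums on the right are nonnegative, so $y^-_{ab}\le y(U-a)+y(U-b)$. Summing over pairs gives $y^-(U)\le(r+1)r\,y(U)$.

Let $|U|=2r+2$, and let $M$ be a matching in $U$ that leaves $2j$ vertices unmatched. Form a random set $J$ as follows. Take one end of each edge of $M$, uniformly and independently. If $j\ge1$, independently add a uniformly random set of $\xi$ unmatched vertices, where
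$$\mathbb P(\xi=j-1)=\frac j{2j+2},\qquad\mathbb P(\xi=j)=\frac12,\qquad\mathbb P(\xi=2j)=\frac1{2j+2}.$$
Then $\mathbb E\xi=j$ and $\mathbb E[\xi(\xi-1)]=\frac14\cdot2j(2j-1)$. So $J$ contains no edge of $M$ and contains each other pair of $U$ with probability $\frac14$. Also $|J|\ge r$. Hence
$$y(U)-\sum_{e\in M}y_e=4\,\mathbb E\,y(J)\ge0.\tag{7}$$
Partition $\binom U2$ into $2r+1$ perfect matchings, and apply (7) to the positive edges of each. Summing gives $(2r+1)y(U)\ge y^+(U)=y(U)+y^-(U)$, as required. ∎

**Lemma 9.** Let $I$ be as in Lemma 7. If $\mathbb E[\beta(|I|)\mid e\subseteq I]\ge0$ whenever $\phi(e)>0$, then $\phi$ is $r$-decomposable.

*Proof.* For valid $y$, Lemma 8 gives
$$x^2\sum_ey_e\phi(e)=\mathbb E\,y(I)\ge\sum_ey_e^-\,\mathbb E\big[\beta(|I|)\mathbf 1_{e\subseteq I}\big]\ge0.\qquad∎$$

**Proof of Theorem 3.** Take $\lambda=\lambda(\phi)$, $\theta=\frac13$ and $x=\frac1{3(\lambda+1)}$. Then $\alpha=2$ and $\rho=\frac16$. Fix $e$ with $\phi(e)>0$ and use the notation of Lemma 7. We have $Y\ge14r/3$ and $\operatorname{Var}X\le\frac43\mu$. By the AM–GM inequality, $\sqrt{Y/6}\le\frac Y{28}+\frac76$, so
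$$\mu\ge\frac{27}{28}Y-\frac32\ge\frac{9r-3}2.$$

We claim that, for every value of $X$,
$$2r\,\beta(X+2)\ge1-\frac{(2r+1)(X-\mu)^2}{(\mu-r+3)^2}.\tag{8}$$
If $X\le r-3$, the right side is at most $-2r$. If $r-2\le X\le2r-1$, then $\mu-X\ge(\mu-r+3)/2$, so the right side is negative. If $X\ge2r$, the left side equals $1$. This proves (8).

The function $\mu/(\mu-r+3)^2$ is decreasing for $\mu>r-3$. So the expectation of the fraction in (8) is at most
$$\frac{(2r+1)\cdot\frac43\cdot\frac{9r-3}2}{\left(\frac{7r+3}2\right)^2}=\frac{48r^2+8r-8}{49r^2+42r+9}<1.$$
Lemma 9 completes the proof. ∎

**Proof of Theorem 4.** Let $\phi$ be the indicator function of the graph $G$, and put $D=n-\delta(G)$. The row sums of $M_\phi$ are at most $D-1$, so $\lambda(\phi)+1\le D$. Every edge lies in at least $n-2D$ triangles. The first statement now follows from Theorem 3.

For the second, fix $\theta<\frac12$ with $c:=(2+\varepsilon)\theta>1$. Apply Lemma 7 with $\nu$ constant, $\lambda=D-1$ and $x=cr/n\le\theta/D$. For every edge $e$ we have $cr-1\le Y\le cr$, so part (a) gives $\mu\ge cr-O_\varepsilon(\sqrt r)$. By part (c), $\mathbb P(X<r)\le\exp(-\Omega_\varepsilon(r))$. Therefore
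$$\mathbb E[\beta(|I|)\mid e\subseteq I]\ge\frac1{r(r+1)}-2\exp(-\Omega_\varepsilon(r))>0$$
for large $r$, and Lemma 9 applies. ∎

## 4. Fractional factors

The next lemma is the source of the term $\binom r2$. It is a fractional relative of a theorem of Akiyama and Frankl [1], with no divisibility assumption.

**Lemma 10.** Let $t\ge2$, and let $F$ be a graph with $D$ vertices and at most $D+1-\binom{t+1}2$ edges. Call $F$ *exceptional* if, for some $j\in\{t,t+1\}$, we have $D=jt-1$ and $F$ is $K_j$ together with isolated vertices. Then the complement of $F$ has a fractional $K_t$-factor if and only if $F$ is not exceptional. Exceptional graphs have exactly $D+1-\binom{t+1}2$ edges.

*Proof.* Call a graph *good* if its complement has a fractional $K_t$-factor. We use the identity
$$jt-\binom{t+1}2=\binom j2-\binom{t+1-j}2\qquad(1\le j\le t+1).\tag{9}$$
It gives the last assertion of the lemma. An exceptional graph is not good: a factor would have total weight $D/t<j$, while each independent set contains at most one vertex of $K_j$.

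For the converse we need three facts. They apply to any graph $F$ on $D\ge t$ vertices, with $s=\lfloor D/t\rfloor$.

**(A) If $\Delta(F)<s$, then $F$ is good.** Let $y_1\le\dots\le y_D$ be vertex weights with nonnegative sum on every independent $t$-set. By Farkas' lemma, it suffices to show that $\sum_jy_j\ge0$.

Build an independent $t$-set greedily, always taking the available vertex of least index. Each choice excludes at most $s$ vertices, so the $i$th choice has index at most $(i-1)s+1$. Hence $\sum_{i=1}^ty_{(i-1)s+1}\ge0$. The step function equal to $y_j$ on $[j-1,j)$ is at least $y_{(i-1)s+1}$ on $[(i-1)D/t,iD/t)$. Integrating gives $\sum_jy_j\ge0$.

**(B) If $e(F)\le D-t$, then every independent set of size at most $t$ extends to an independent $t$-set.** This holds because $F$ has at least $t$ components. Note also that if deleting an independent $t$-set leaves a good graph, then $F$ is good.

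**(C) If $s\le t$ and $e(F)<\binom{s+1}2$, then $F$ is good.** We use induction on $s$. By (A), we may assume that some vertex has degree at least $s$, which forces $s\ge2$. We have
$$e(F)\le\frac{(s-1)(s+2)}2\le(s-1)t\le D-t.$$
By (B), we can delete an independent $t$-set containing this vertex. Fewer than $\binom s2$ edges remain, so induction applies.

We now prove the lemma by induction on $D$. Its hypothesis implies $e(F)\le D-t$, so $D\ge t$ and (B) applies. By (A), we may assume that some vertex $v$ has degree at least $s$.

If $s>t$, delete an independent $t$-set containing $v$. At most $(D-t)-\binom{t+1}2$ edges remain. The remaining graph is therefore not exceptional, and it is good by induction.

If $s\le t$, then $D+1\le(s+1)t$, and (9) gives $e(F)\le\binom{s+1}2-\binom{t-s}2$. By (C), we may assume that $e(F)=\binom{s+1}2$. This forces $D=(s+1)t-1$ and $s\in\{t-1,t\}$.

Suppose some independent set of size at most two meets more than $s$ edges. Then $s\ge2$. Extend this set by (B), delete the resulting $t$-set, and apply (C) to see that $F$ is good. Otherwise $v$ has degree exactly $s$ and all its non-neighbours are isolated. Then all $\binom{s+1}2$ edges lie among $v$ and its neighbours, so $F$ is exceptional. ∎

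## 5. Proofs of Theorems 1 and 2

A graph with $m$ edges has spectral radius at most $\sqrt{2m}$, which is the Frobenius norm of its adjacency matrix.

**Lemma 11.** Let $G$ have $m$ missing edges, and suppose that $G[N(v)]$ has a fractional $K_{r-1}$-factor. If every edge of $G-v$ lies in at least $20r\sqrt m+14r^2-3$ triangles of $G$, then $G$ has a fractional $K_r$-decomposition.

*Proof.* Add $v$ to each clique of the factor. The resulting weighted $r$-cliques cover every edge at $v$ exactly. They put a load $\ell(uw)\le1$ on each edge of $G-v$, and $\sum_w\ell(uw)\le r-2$ for every $u\ne v$.

Let $\phi=\mathbf 1_{G-v}-\ell$ be the remaining weighting on $V\setminus\{v\}$. Then $\lambda(\phi)\le\sqrt{2m}+r-2$. For every edge $e$ of $G-v$,
$$T_\phi(e)\ge(20r\sqrt m+14r^2-3)-1-2(r-2)\ge14r(\sqrt{2m}+r-1).$$
So $\phi$ is $r$-decomposable by Theorem 3. ∎

**Proof of Theorem 2.** Necessity was noted in the introduction. Write $\bar d(u)$ for the number of missing edges at $u$.

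(a) Let $uw$ be an edge of $G-v$, and let $\sigma$ be the number of missing edges of $G-v$ that meet $\{u,w\}$. Then $\sigma\le2\bar d(v)$ and $\sigma\le m-\bar d(v)$, so $\sigma\le2m/3$. Thus $uw$ lies in at least $n-3-2m/3$ triangles, and Lemma 11 applies.

(b) Since $m\ge0$, we have $\sqrt n\ge100$. Call an edge $uw$ *poor* if $\bar d(u)+\bar d(w)>n-90\sqrt n$. Every other edge lies in at least
$$90\sqrt n-2\ge60\sqrt m+123$$
triangles. Two disjoint poor edges would force $m>2n-180\sqrt n-6$, which is impossible. So either some vertex $v$ lies in all poor edges, or the poor edges form a triangle.

In the first case, apply Lemma 11. In the second, give that triangle weight $1$ and delete its edges. The remaining graph has $\lambda\le\sqrt{2(m+3)}\le2\sqrt n$. Each of its edges lies in at least $90\sqrt n-4\ge42(2\sqrt n+1)$ triangles, so Theorem 3 applies.

For the example, take two paths $p_1p_2abp_3p_4$ and $p'_1p'_2abp'_3p'_4$ in $K_{n-2}$ that share only $a$ and $b$. Delete the ten chords of each path. Add a vertex $u$ joined exactly to the first path, and a vertex $u'$ joined exactly to the second. There are $20+2(n-8)+1=2n+5$ missing edges.

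A six-vertex path has a unique fractional perfect matching, and it gives the middle edge weight $1$. A decomposition would thus give weight $1$ to both $uab$ and $u'ab$, which is impossible.

However, every other vertex $z$ also has a fractional perfect matching in its neighbourhood. Match whichever of $u,u'$ lie in $N(z)$ to distinct neighbours of $z$ on the respective paths. For large $n$, the rest of $N(z)$ has a Hamilton cycle by Dirac's theorem [6], and we give its edges weight $\frac12$. ∎

**Proof of Theorem 1(a) and (b).** Let $n\ge4000r^2$, and let $G$ have $m\le n-\binom r2$ missing edges. Since $\sqrt n\ge63r$, we have $n/3\ge21r\sqrt n\ge20r\sqrt m+14r^2$. So Theorem 2(a) applies.

Let $v$ have minimum degree $D$, and let $F$ be the complement of $G[N(v)]$. Then
$$e(F)\le m-(n-1-D)\le D+1-\binom r2.$$
By Lemma 10 with $t=r-1$, the graph $G$ has a fractional $K_r$-decomposition unless $F$ is exceptional.

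If $F$ is exceptional, both inequalities are equalities. Then $m=n-\binom r2$, and every missing edge lies in $F$ or contains $v$. So $G$ is one of the two graphs in (b). Conversely, both these graphs have $n-\binom r2$ missing edges by (9). Neither is decomposable, by Lemma 10 applied to the neighbourhood of the centre of the star.

The weighted statement follows by convexity. Indeed, for an integer $m$, every vector with entries in $[0,1]$ and sum at most $m$ is a convex combination of $0$–$1$ vectors with sum at most $m$. ∎

**Proof of Theorem 1(c).** Let $n=r(r-1)$. Choose an $r$-set $A$ and delete all but one of the edges inside it. This removes $\binom r2-1=n-\binom r2-1$ edges. If $\omega$ were a fractional $K_r$-decomposition, double counting would give
$$\sum_K\omega(K)=n-2+\frac2n,\qquad\sum_K\omega(K)\binom{|K\cap A|}2=1,$$
$$\sum_K\omega(K)|K\cap A|=\frac{r(n-r)+2}{r-1}=n-1+\frac1{r-1}.$$
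Every integer $i\ge0$ satisfies $i\le1+\binom i2$. Hence $\frac1{r-1}\le\frac2n$, which is false for $r\ge3$.

Now let $n\ge2r+2$. A graph with a vertex of degree $1$ shows that $f(n,r)<n$. Next, delete all edges inside a set of $j=\lceil n/(r-1)\rceil$ vertices. The cliques through a vertex outside this set would have total weight $(n-1)/(r-1)<j$, so they cannot cover its $j$ edges to the set. Thus $f(n,r)<\binom j2=O(n^2/r^2)$.

For the lower bound, averaging (7) over all $(2r+2)$-sets gives $f(n,r)\ge1$. If $m\ge1$ edges are missing, then every edge lies in at least $n-2-m$ triangles. Theorem 3 therefore applies whenever $n\ge3m+34r\sqrt m$. Together these facts give $f(n,r)=\Omega(\min\{n,n^2/r^2\})$. ∎

## 6. Hypergraphs

Fix $r>k\ge2$. For $\phi:\binom Vk\to[0,1]$ and a $k$-set $e$, put
$$T_\phi(e)=\sum_{z\notin e}\ \prod_{S\in\binom e{k-1}}\phi(S\cup\{z\}).$$
As in [3], we correct an approximate decomposition into larger cliques.

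**Lemma 12.** Fix $c>0$ and let $n$ be sufficiently large. Suppose that $\sum_e(1-\phi(e))\le n/c$, and that $T_\phi(e)\ge cn$ whenever $\phi(e)>0$. Then $\phi$ has a fractional $K_r^{(k)}$-decomposition.

*Proof.* The inclusion matrix of $k$-subsets against $r$-subsets of an $(r+k)$-set is invertible [10]. The all-ones edge weighting comes from strictly positive clique weights. So there is $\eta>0$ such that every weighting of $K_{r+k}^{(k)}$ with values in $[1-\eta,1+\eta]$ is a nonnegative combination of $r$-cliques.

Choose $\gamma>0$ small in terms of $c,\eta,r$. Call a $(k-1)$-set $S$ *heavy* if $\sum_{z\notin S}(1-\phi(S\cup\{z\}))>\gamma n$. There are at most $k/(c\gamma)$ heavy sets, so their union $A$ has bounded size.

For an $(r+k)$-set $U$, let $w(U)=\prod_{e'\in\binom Uk}\phi(e')$. For every $k$-set $e$,
$$\sum_{U\supseteq e,\ U\cap A=e\cap A}w(U)=\phi(e)\left(\frac{T_\phi(e)^r}{r!}+O(n^{r-1})\right).\tag{10}$$
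To see this, drop the factors $\phi(e')$ with $|e'\setminus e|\ge2$. This changes the sum by at most $\phi(e)\cdot(n/c)\cdot n^{r-2}$. What remains agrees with the expansion of $\phi(e)T_\phi(e)^r/r!$, except for the $O(n^{r-1})$ terms with a repeated vertex or a vertex in $A$.

If $e\cap A=e'\cap A$, then $e$ and $e'$ contain the same heavy sets. Hence
$$|T_\phi(e)-T_\phi(e')|\le k\gamma n+O(1).\tag{11}$$

For each set $J$ of the form $e\cap A$ with $\phi(e)>0$, fix one such edge $e_J$. Give every $U$ with $U\cap A=J$ the weight $r!\,w(U)/T_\phi(e_J)^r$, and give all other $U$ weight $0$. Let $\psi(e)$ be the resulting load on $e$.

If $\phi(e)=0$, then $\psi(e)=0$. Otherwise put $J=e\cap A$. Only $O(n^{r-1})$ sets $U\supseteq e$ have $U\cap A\ne J$, and each has weight $O(\phi(e)n^{-r})$. So (10) gives
$$\psi(e)=\phi(e)\left(\left(\frac{T_\phi(e)}{T_\phi(e_J)}\right)^r+O(1/n)\right).$$
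By (11) and the choice of $\gamma$, we get $|\phi(e)/\psi(e)-1|\le\eta$ for large $n$. On each $U$ of positive weight, decompose the weighting $\phi/\psi$ into $r$-cliques. Adding these decompositions, each multiplied by the weight of its set $U$, decomposes $\phi$. ∎

**Proof of Theorem 5.** Put $t=r-k+1$. For a $(k-1)$-set $S$, let $\bar d(S)$ be the number of missing edges containing $S$. Choose $S_0$ maximising $\bar d$, and let $N$ be the set of vertices that complete $S_0$ to an edge. Then $|N|=n-k+1-\bar d(S_0)$, so at most $|N|-\binom{t+1}2$ missing edges do not contain $S_0$.

Each missing edge inside $S_0\cup N$ has at least two vertices in $N$. Choose one such pair from each, forming a graph $F$ on $N$. By Lemma 10, the complement of $F$ has a fractional $K_t$-factor. Adding $S_0$ to its cliques gives weighted $r$-cliques of the hypergraph that cover each edge containing $S_0$ exactly.

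Every vertex outside $S_0$ lies in cliques of total weight at most $1$. So every edge has load at most $1$, and the edges containing any $(k-1)$-set $S\ne S_0$ have total load at most $r$. The total load is $O(n)$. Let $\phi$ be the remaining weighting, so that $\sum_e(1-\phi(e))=O(n)$.

Suppose that $\phi(e)>0$. Then $S_0\not\subseteq e$. Put $\sigma=\sum_{S\in\binom e{k-1}}\bar d(S)$. We have $\sigma\le k\bar d(S_0)$. Two distinct $(k-1)$-sets lie in at most one common $k$-set, so also $\sigma+\bar d(S_0)\le n+O(1)$. Therefore
$$T_\phi(e)\ge n-k-\sigma-kr\ge\frac n{k+1}-O(1),$$
and Lemma 12 completes the decomposition.

For sharpness, choose disjoint sets $S$ and $N$ of sizes $k-1$ and $t^2-1$. Choose also a $(k-2)$-set $S'\subseteq S$ and a $t$-set $J\subseteq N$. Delete the edges $S\cup\{z\}$ with $z\notin S\cup N$, and the edges $S'\cup\{a,b\}$ with distinct $a,b\in J$. This removes $n-k+2-\binom{t+1}2$ edges.

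In a decomposition, the cliques containing $S$ would have total weight $|N|/t<t$. Each contains at most one vertex of $J$, so they cannot cover the $t$ edges $S\cup\{a\}$ with $a\in J$. ∎

## 7. An open problem

By Theorem 1, the least $n_0(r)$ such that $f(n,r)=n-\binom r2-1$ for all $n\ge n_0(r)$ satisfies
$$r^2-r+1\le n_0(r)\le4000r^2.$$
The constant $4000$ has not been optimised. I conjecture that $n_0(r)=r^2-r+1$. For $r=3$ this is the theorem of Gruslys and Letzter. For $r\ge4$ it remains open.
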